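\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\mathrm{diag}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{$\ell_p$ regression at the cost of least squares,\\ and the barrier parameter of $\ell_p$ balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study high-accuracy $\ell_p$ regression with an $n\times d$ matrix having $Z$ non-zero entries. For every $1<p<\infty$ we give a randomized algorithm running in time $O^*(Z+d^\omega+\min\{nd,d^{p/2}\})$, where $O^*$ hides logarithms and a function of $p$. The whole computation thus costs no more than $O^*(1)$ dense matrix-vector products and $O^*(1)$ matrix inversions, which removes the factor $n^{|1/2-1/p|}$ from the main theorem of Bubeck, Cohen, Lee and Li. It matches the running time of least squares for all $p$ on dense matrices, and for all $p\le2\omega$ on arbitrary matrices. We also prove their conjecture on barriers, with the optimal order: for $p\ne2$, every self-concordant barrier on the $\ell_p^n$ unit ball, symmetric or not, has parameter $\Omega_p(n)$.
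\end{abstract}

\section{Introduction}
The $\ell_p$ regression problem is
\begin{equation}\label{eq:problem}
\min_{x\in\R^d}F(x),\qquad F(x):=c\cdot x+\|Ax-b\|_p^p,
\end{equation}
where $A\in\R^{n\times d}$ has rows $a_1,\dots,a_n$ and $1<p<\infty$. We assume that $A$ has full column rank and no zero row, and we write $Z$ for its number of non-zero entries. For $p=2$ this is least squares, which is solved to high accuracy in time\footnote{We count operations on real numbers, including powers and random draws. The notation $O^*$ hides polylogarithms in $n$ and in the accuracy, and a factor depending only on $p$. In our results this factor is polynomial in $p$ for $p\ge2$, and is $q^{O(q)}$ for $p<2$, where $q=p/(p-1)$. We let $\omega$ be any exponent such that $d\times d$ matrices can be multiplied in time $O(d^\omega)$. By \cite{OAI26} any $\omega>9/4$ will do.} $O^*(Z+d^\omega)$ \cite{CW13,CLMMPS15}. The question is how much more the other values of $p$ cost.

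Bubeck, Cohen, Lee and Li \cite{BCLL18} solve \eqref{eq:problem} with $O^*(n^{|1/2-1/p|})$ dense matrix-vector products and $O^*(1)$ matrix inversions, and also in time $O^*(Z+d^\omega+d^{\max(p,q)/2+1})$. Our main result, Theorem \ref{th:main}, is the running time
\begin{equation}\label{eq:time}
O^*\big(Z+d^\omega+d^2(n/d)^{\alpha}\big),\qquad
\alpha:=\begin{cases}0&\text{if }p\le4,\\ \frac{p-4}{p-2}&\text{if }p>4.\end{cases}
\end{equation}
The last term is at most $nd$. For $p>4$ it equals $n^\alpha(d^{p/2})^{1-\alpha}$, so it is also at most $n+d^{p/2}$. We therefore obtain $O^*(nd+d^\omega)$ for every $p$, and $O^*(Z+d^\omega)$ for every $p\le2\omega$.

The same paper shows that a \emph{symmetric} self-concordant barrier on the $\ell_p^n$ ball has parameter at least $n/\mathrm{polylog}(n)$. Without symmetry it obtains roughly $n^{1/3}$, and it conjectures that symmetry is not needed. Theorem \ref{th:barrier} proves the conjecture and removes the logarithms.

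There has been much progress on \eqref{eq:problem} since \cite{BCLL18}. Adil, Kyng, Peng and Sachdeva \cite{AKPS19} introduced iterative refinement and obtained the time $O^*(n^\omega+n^{7/3})$. Interior point methods with inverse maintenance also come close to $n^\omega$ \cite{CLS19,LSZ19}; see \cite{Son26} for recent work on linear programs. Tall linear programs are solved in time $O^*(nd+d^{2.5})$ \cite{BLLSSSW21}. For $p>2$, Jambulapati, Liu and Sidford \cite{JLS22} use $O^*(d^{(p-2)/(3p-2)})$ linear systems, hence time $O^*(d^{(p-2)/(3p-2)}(Z+d^\omega))$. Ghadiri, Peng and Vempala \cite{GPV21} give further trade-offs for sparse matrices. To our knowledge, the best input sparsity bound for $p>2$ and general $A$ was still that of \cite{BCLL18}, which matches least squares only for $p\le2\omega-2$. For $p<2$, Jambulapati, Lee, Liu and Sidford \cite{JLLS24} reduce the problem to instances with $O^*(d)$ rows. We use their reduction, so the main novelty of \eqref{eq:time} lies in the range $p>2$.

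We do not reach $O^*(Z+d^\omega)$ for sparse matrices with $p>2\omega$. This remains open, and for large $p$ and very sparse $A$ the bound of \cite{JLS22} can be smaller than \eqref{eq:time}. Our algorithm also works with the rows of $A$, so it does not improve the number of calls to a black-box linear system solver.

Section \ref{sec:ham} describes the method, a randomized discretization of a frictionless Hamiltonian flow. Section \ref{sec:sparse} implements its steps and proves \eqref{eq:time}. Section \ref{sec:lb}, which is independent of the others, contains the lower bound for barriers.

\section{A Hamiltonian method for $\ell_p$ regression}\label{sec:ham}
Until Section \ref{sec:refine} we assume $p\ge2$. We fix a diagonal matrix $R\succeq0$ and a vector $g\in\R^d$, and write $\|y\|_R^2=y^\top Ry$. Iterative refinement reduces \eqref{eq:problem} to the following \emph{residual problem}: make $g\cdot x$ large while keeping $\|Ax\|_R$ and $\|Ax\|_p$ bounded. It suffices to solve it within a factor $O(p)$. The reduction rests on the inequalities
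\begin{equation}\label{eq:breg}
\tfrac p8|s|^{p-2}t^2+2^{-p-1}|t|^p\ \le\ |s+t|^p-|s|^p-p|s|^{p-2}st\ \le\ 2p^2|s|^{p-2}t^2+p^p|t|^p,
\end{equation}
valid for all $s,t\in\R$ \cite[Lemma B.1]{APS19}.

\subsection{Preconditioner}
We use the following result of \cite{CLMMPS15}. Given a matrix $B$ with $d$ independent columns and leverage scores $\sigma_i$, one can compute with high probability, in time $O^*(\mathrm{nnz}(B)+d^\omega)$, a number in $[\sigma_i,2\sigma_i]$ for every $i$, and a matrix $\tilde B$ with $O^*(d)$ rows such that $B^\top B\preceq\tilde B^\top\tilde B\preceq2B^\top B$.

The next lemma is the Lewis weight overestimate of \cite{JLS22}, which follows \cite{CCLY19}. We include the proof to make the dependence on $p$ visible.

\begin{lemma}\label{lem:precond}
In time $O^*(Z+d^\omega)$ one can compute, with probability $0.99$, a probability vector $\mu$ with all $\mu_i\ge1/(2n)$ and a matrix $\tilde A$ with $O^*(d)$ rows, such that $M:=\tilde A^\top\tilde A$, $\Lambda:=R+\diag(\mu)^{1-2/p}$ and $\bar a_i:=\mu_i^{-1/p}a_i$ satisfy
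\[
A^\top\Lambda A\preceq M\preceq2A^\top\Lambda A,\qquad \bar a_i^\top M^{-1}\bar a_i\le D:=8d\quad\text{for all }i.
\]
\end{lemma}
\begin{proof}
For $w\in\R^n_{>0}$ let $\sigma_i(w)$ be the leverage scores of $\diag(w)^{1/2-1/p}A$, and put
\[
\phi_i(w):=\log\frac{\sigma_i(w)}{w_i}=-\frac2p\log w_i-\log\min_{a_i\cdot x=1}\sum_jw_j^{1-2/p}(a_j\cdot x)^2 .
\]
The last expression shows that $\phi_i$ is convex and non-increasing. Let $L=\lceil\log_2(2n)\rceil$ and $w^1_i=d/n$, and compute $w_i^{k+1}\in[\sigma_i(w^k),2\sigma_i(w^k)]$ for $k\le L$. The average $\bar w$ of $w^1,\dots,w^L$ has sum at most $2d$, and
$\phi_i(\bar w)\le\frac1L\log(w_i^{L+1}/w_i^1)\le\log2$.
Add the same constant to all entries of $\bar w$ so that the sum becomes $4d$, and divide by $4d$ to get $\mu$. Then $\mu_i\ge1/(2n)$ and $e^{\phi_i(\mu)}\le8d$. Finally let $\tilde A$ be the spectral approximation of $\Lambda^{1/2}A$, and note that $\bar a_i^\top M^{-1}\bar a_i\le e^{\phi_i(\mu)}$.
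\end{proof}

From now on $\|x\|^2:=x^\top Mx$, $\|z\|_*^2:=z^\top M^{-1}z$ and $y_i(x):=\bar a_i\cdot x$. With this notation
\begin{equation}\label{eq:norms}
f(x):=\frac1p\|Ax\|_p^p=\frac1p\sum_i\mu_i|y_i(x)|^p,\qquad \|Ax\|_R^2+\sum_i\mu_iy_i(x)^2\le\|x\|^2 .
\end{equation}

\subsection{Algorithm}
To motivate the algorithm, consider the flow $\dot x=M^{-1}z$, $\dot z=g-\nabla f(x)$ started at $x=z=0$. Conservation of energy gives $\frac12\|z\|_*^2+f(x)=g\cdot x$. If $g\cdot x$ reaches a small threshold before time $1$, then $f(x)$ is small at that moment and $x$ is a good solution. Otherwise $z(1)=g-\int_0^1\nabla f(x)$ is small, which certifies that no much better solution exists.

Such flows have been used for optimization in \cite{DJ19,Wan24,FW25}, and the decay of the average gradient appears in \cite{DJ19}. Our point is that \emph{both} right-hand sides can be replaced by unbiased estimates, in the spirit of \cite{CHW12,CLS19,LSZ19}, and that $O(p^4d)$ steps are then enough. The matrix $M^{-1}$ is then applied only to random vectors drawn in advance.

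Let $\beta=1/(100p)$, let $T$ be the smallest power of two with $T\ge10^4p^4D$, and let $h=1/T$. The algorithm is as follows.
\begin{itemize}
\item If $\|g\|_*^2>D$, return $M^{-1}g/\|g\|_*^2$.
\item Draw independent $\xi_0,\dots,\xi_{T-1}\sim\mathcal N(0,M^{-1})$, and set $x_0=z_0=0$.
\item For $t=0,1,\dots,T$:
\begin{itemize}
\item If $g\cdot x_t\ge\beta$ or $t=T$, return $x_t$.
\item Compute an estimate $v_t$ of $\nabla f(x_t)$, and set
\[
x_{t+1}=x_t+h(\xi_t\cdot z_t)\xi_t,\qquad z_{t+1}=z_t+h(g-v_t).
\]
\end{itemize}
\end{itemize}
The $\xi_t$ are the columns of the product of $M^{-1}\tilde A^\top$ with a standard Gaussian matrix, so together they cost $O^*(d^\omega)$. Apart from the computation of $v_t$, a step costs $O(d)$.

Let $H_t=\frac12\|z_t\|_*^2+f(x_t)$, and call $t$ \emph{safe} if $H_t\le1/p$ and $\|x_t\|\le2$. At a safe time $\|z_t\|_*\le1$ and $\|Ax_t\|_p\le1$. Let $\tau$ be the first time which is unsafe or at which the loop returns. The algorithm does not need to know whether a time is safe. We write $\E_t$ for expectation conditional on the steps before $t$.

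\begin{lemma}\label{lem:key}
Assume that $\|g\|_*^2\le D$ and that, for $t<\tau$,
\begin{equation}\label{eq:oracle}
\E_tv_t=\nabla f(x_t),\qquad\E_t\|v_t\|_*^2\le160D .
\end{equation}
Then with probability at least $0.9$ the time $\tau$ is safe and
\[
\text{either}\quad g\cdot x_\tau\ge\beta,\qquad\text{or}\quad\tau=T\ \text{ and }\ \Big\|g-\frac1T\sum_{t<T}\nabla f(x_t)\Big\|_*\le2 .
\]
Furthermore, for every $j$ dividing $T$,
\begin{equation}\label{eq:variation}
\sum_{k=1}^{T/j}\E\|x_{(kj)\wedge\tau}-x_{(kj-j)\wedge\tau}\|^2\le3 .
\end{equation}
\end{lemma}

\subsection{Proof of Lemma \ref{lem:key}}
Write $\Delta_t=x_{t+1}-x_t$ and let $t<\tau$. Then
\[
\E_t\Delta_t=hM^{-1}z_t,\qquad\E_t\|\Delta_t\|^2=h^2(d+2)\|z_t\|_*^2\le h^2D .
\]
If $\|u\|_*^2\le D$, then $u\cdot\Delta_t$ is $h$ times a product of two centered Gaussians of variances at most $D$ and $1$. The Cauchy--Schwarz inequality gives
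\begin{equation}\label{eq:moments}
\E_t(u\cdot\Delta_t)^2\le3h^2D,\qquad\E_t|u\cdot\Delta_t|^p\le(2ph\sqrt D)^p .
\end{equation}

We first control the energy. Let $r_t=f(x_{t+1})-f(x_t)-\nabla f(x_t)\cdot\Delta_t$. We apply the upper bound in \eqref{eq:breg} to each row, and then \eqref{eq:moments} with $u=\bar a_i$. Since $\sum_i\mu_i|y_i(x_t)|^{p-2}\le1$ and $2p^2h\sqrt D\le1$,
\[
\E_tr_t\le6ph^2D+\tfrac1p(2p^2h\sqrt D)^p\le(6p+4p^3)h^2D .
\]
Next,
\[
H_{t+1}-H_t-g\cdot\Delta_t=hz_t^\top M^{-1}(g-v_t)-(g-\nabla f(x_t))\cdot\Delta_t+\tfrac{h^2}2\|g-v_t\|_*^2+r_t .
\]
The first two terms on the right cancel in conditional expectation. Hence
\[
\E_t[H_{t+1}-H_t-g\cdot\Delta_t]\le(161+6p+4p^3)h^2D\le26p^3h^2D .
\]
Summing over $t<\tau\le T$ gives $\E H_\tau\le\E\,g\cdot x_\tau+26p^3hD\le\E\,g\cdot x_\tau+\beta$. Since $g\cdot x_{\tau-1}<\beta$, the bound \eqref{eq:moments} with $u=g$ gives
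\[
\E\,g\cdot x_\tau\le\beta+\Big(\E\sum_{t<\tau}(g\cdot\Delta_t)^2\Big)^{1/2}\le\beta+\sqrt{3hD}\le2\beta .
\]
So $\E H_\tau\le3\beta$. As $H_\tau\ge0$, Markov's inequality yields $\mathbb P(H_\tau>1/p)\le0.03$.

We now control the position. The increment of $x_{t\wedge\tau}$ over $j$ consecutive steps is the sum of a drift of norm at most $jh$ and a martingale increment with second moment at most $jh^2D$. Taking $j=T$ gives $\mathbb P(\|x_\tau\|>2)\le hD$. It also follows that the sum in \eqref{eq:variation} is at most $\frac Tj(2j^2h^2+2jh^2D)\le3$.

Finally let $m=h\sum_{t<\tau}(v_t-\nabla f(x_t))$. By \eqref{eq:oracle}, $\mathbb P(\|m\|_*>1)\le160hD$. Since $hD\le10^{-4}$, with probability at least $0.9$ the time $\tau$ is safe and $\|m\|_*\le1$. On this event, if $g\cdot x_\tau<\beta$ then $\tau=T$, and $g-\frac1T\sum_{t<T}\nabla f(x_t)=z_T+m$ has norm at most $2$. \qed

\section{Input sparsity algorithm}\label{sec:sparse}
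It remains to produce the estimates $v_t$. We split the gradient at a threshold $\theta$. Rows with $|y_i|\lesssim\theta$ are sampled with probability proportional to $\mu_iy_i^2$. Rows with $|y_i|\gtrsim\theta$ are tracked explicitly, which is affordable because of \eqref{eq:variation}. The tools are standard: heavy hitters on a dyadic schedule \cite{BLSS20}, and rejection sampling to hide a sketch from adaptive queries (see e.g.\ \cite{CJJS24}).

\subsection{Sampling and searching the rows}
We need two operations.
\begin{itemize}
\item $\textsc{Sample}(x)$, for $\|x\|\le2$, returns each index $i$ with probability exactly $\mu_iy_i(x)^2/8$, and otherwise returns nothing.
\item $\textsc{Heavy}(x,\delta)$ returns the set $\{i:|y_i(x)|\ge\delta\}$.
\end{itemize}

\begin{lemma}\label{lem:ds}
After $O^*(Z)$ preprocessing one can answer $Q=\mathrm{poly}(n,p)$ adaptively chosen queries, in time $O^*(d)$ for \textsc{Sample} and $O^*(d+nd\|x\|^2/\delta^2)$ for \textsc{Heavy}. More precisely, the interaction can be coupled with one that uses the exact operations so that, with probability $0.99$, all answers agree and these time bounds hold.
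\end{lemma}
\begin{proof}
Place the rows at the leaves of a binary tree of depth at most $L=\lceil\log_2(2n)\rceil$, and identify a node with its set $I$ of leaves. Let $m_I(x)=\sum_{i\in I}\mu_iy_i(x)^2$, so that $m_{[n]}(x)\le\|x\|^2$ by \eqref{eq:norms}. Draw independent $G_i\sim\mathcal N(0,\frac1k\mathrm{Id}_k)$ with $k=O(L^2\log(nQ))$. At node $I$ store the non-zero columns of the $k\times d$ matrix $S_I=\sum_{i\in I}\sqrt{\mu_i}\,G_i\bar a_i^\top$. This takes time $O^*(Z)$ in total, and $\tilde m_I(x):=\|S_Ix\|_2^2$ can be evaluated in time $O(kd)$.

Say that the sketch is \emph{accurate at $x$} if every $\tilde m_I(x)$ is within a factor $e^{1/(4L)}$ of $m_I(x)$. By $\chi^2$ concentration, this fails for a fixed $x$ with probability at most $1/(100Q)$. Suppose that the sketch is accurate at $x$.

For \textsc{Sample}, return nothing if $\tilde m_{[n]}=0$. Otherwise descend from the root, choosing each child with probability proportional to its value of $\tilde m$. Leaf $i$ is reached with a known probability $\pi_i\ge e^{-1/2}m_{\{i\}}/m_{[n]}\ge m_{\{i\}}/8$. Compute $m_{\{i\}}$ exactly and accept with probability $m_{\{i\}}/(8\pi_i)$.

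For \textsc{Heavy}, explore from the root the nodes with $\tilde m_I\ge\delta^2/(4n)$, and test the leaves exactly. Since $\mu_i\ge1/(2n)$, no index with $|y_i(x)|\ge\delta$ is missed. At each depth at most $8n\|x\|^2/\delta^2$ nodes pass the threshold.

Thus, conditionally on the $G_i$, the answer has exactly the required law whenever the sketch is accurate at the query. The two interactions can therefore be coupled to agree until the first inaccurate query. In the exact interaction the queries are independent of the $G_i$, so a union bound finishes the proof.
\end{proof}

\subsection{Estimating the gradient}
\begin{lemma}\label{lem:grad}
Let $\theta\ge1$ and $K=\lceil\theta^{\max(p-4,0)}\rceil$. With the exact operations, charged as in Lemma \ref{lem:ds}, one can produce estimates $v_t$ satisfying \eqref{eq:oracle} for all $t<\tau$, at total expected cost $O^*(n+Kd^2+nd/\theta^2)$.
\end{lemma}
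\begin{proof}
We maintain a vector $\tilde y$, initially $0$. Let $L'=1+\log_2T$ and $\delta=\theta/(2pL')$. At time $t\ge1$, for each power of two $j$ dividing $t$, call $\textsc{Heavy}(x_t-x_{t-j},\delta)$ and reset $\tilde y_i=y_i(x_t)$ for every index returned.

Let $s$ be the last time at which $\tilde y_i$ was reset, or $s=0$ if there is none. The interval $(s,t]$ is a disjoint union of at most $2L'$ dyadic intervals, and $i$ was returned for none of them. Writing $y_i=y_i(x_t)$, we get
\[
|\tilde y_i-y_i|\le\theta/p\qquad\text{for all }i .
\]
Let $S=\{i:|\tilde y_i|\ge\theta\}$. We keep the weights $\mu_i|\tilde y_i|^{p-1}$, $i\in S$, and their sum $W$ in a balanced tree, so that updating and sampling take time $O(\log n)$.

Now let $t<\tau$. Then $\sum_i\mu_i|y_i|^k\le1$ for all $0\le k\le p$. We estimate separately the terms with $i\in S$ and $i\notin S$ in
\[
\nabla f(x_t)=\sum_i\mu_i|y_i|^{p-2}y_i\,\bar a_i .
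\]
If $S$ is empty let $v'=0$. Otherwise draw $i\in S$ with probability $\mu_i|\tilde y_i|^{p-1}/W$, and let
\[
v'=W|\tilde y_i|^{1-p}|y_i|^{p-2}y_i\,\bar a_i .
\]
This is unbiased for the sum over $S$. For $i\in S$ the ratio $|y_i/\tilde y_i|^{p-1}$ lies in $[1/e,e]$. Hence $W\le e$ and $\|v'\|_*^2\le e^4D$.

For the other rows, call $\textsc{Sample}(x_t)$ independently $K$ times. A call contributes $8|y_i|^{p-2}\bar a_i/y_i$ if it returns some $i\notin S$, and $0$ otherwise. Let $v''$ be the average of the $K$ contributions. It is unbiased for the sum over $i\notin S$, and this sum has norm at most $\sqrt D$. One contribution has second moment at most
\[
8D\sum_{i\notin S}\mu_i|y_i|^{2p-4}\le8eDK .
\]
Indeed, for $p\le4$ we have $2p-4\le p$. For $p>4$ and $i\notin S$ we have $|y_i|^{p-4}\le((1+1/p)\theta)^{p-4}\le eK$. So $v_t=v'+v''$ is unbiased and $\E_t\|v_t\|_*^2\le2(e^4+1+8e)D\le160D$.

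Forming the estimates costs $O^*(n+TKd)$. By Lemma \ref{lem:key}, \eqref{eq:variation} holds for each of the $L'$ values of $j$. The calls to \textsc{Heavy} and the resets before time $\tau$ therefore cost $O^*(Td+nd/\delta^2)$ in expectation.
\end{proof}

We can now solve the residual problem.

\begin{lemma}\label{lem:residual}
Let $p\ge2$ and $q=p/(p-1)$. There is an algorithm running in time \eqref{eq:time} such that, with probability at least $1/2$, one of the following holds.
\begin{enumerate}
\item[(a)] It returns $x$ with $g\cdot x\ge1/(100p)$, $\|Ax\|_R\le2$ and $\|Ax\|_p\le1$.
\item[(b)] There are $u,u'\in\R^n$ with $g=A^\top(u+Ru')$, $\|u\|_q\le4$ and $\|u'\|_R\le3$, and the algorithm can compute them in additional time $O^*(n^\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\|g\|_*^2>D$, the returned point has $g\cdot x=1$ and $\|x\|\le D^{-1/2}$. Then $|y_i(x)|\le1$ for all $i$, and (a) holds.

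Otherwise use Lemma \ref{lem:grad} with $\theta=\sqrt d$ if $p\le4$, and with $\theta=(n/d)^{1/(p-2)}$ if $p>4$. In both cases $Kd^2+nd/\theta^2=O(n+d^2(n/d)^\alpha)$. Abort if the running time exceeds $100$ times our bound on the expected cost. By Lemmas \ref{lem:precond}, \ref{lem:key}, \ref{lem:ds} and Markov's inequality, with probability at least $1/2$ the algorithm stops at time $\tau$ and the conclusion of Lemma \ref{lem:key} holds. If $g\cdot x_\tau\ge\beta$, then (a) follows from the safety of $\tau$ and \eqref{eq:norms}.

In the other case let $\bar u=\frac1T\sum_{t<T}|Ax_t|^{p-2}Ax_t$, with entrywise operations. Then $\|\bar u\|_q\le1$, and $r:=g-A^\top\bar u$ has $\|r\|_*\le2$. The vector $u'=A(A^\top\Lambda A)^{-1}r$ satisfies $A^\top\Lambda u'=r$ and $\|u'\|_\Lambda^2\le2\|r\|_*^2\le9$. H\"older's inequality gives $\|\diag(\mu)^{1-2/p}u'\|_q\le\|u'\|_\Lambda$. So (b) holds with $u=\bar u+\diag(\mu)^{1-2/p}u'$. All the vectors $Ax_t$ are obtained from one matrix product, so $u$ and $u'$ cost $O^*(n^\omega)$.
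\end{proof}

\subsection{Running time for $\ell_p$ regression}\label{sec:refine}
For $p<2$ we need the following special case of a sparsification theorem.

\begin{lemma}[Theorem 1.1 in \cite{JLLS24}]\label{lem:glm}
Let $\gamma_1,\dots,\gamma_n:\R\to\R_+$ be computable in constant time. Suppose that each $h_i=\sqrt{\gamma_i}$ satisfies $|h_i(s)-h_i(t)|\le h_i(s-t)$, and $h_i(\lambda t)\ge\sqrt\lambda\,h_i(t)$ for $\lambda\ge1$. Let $\Gamma(x)=\sum_i\gamma_i(a_i\cdot x)$. In time $O^*(Z+d^\omega)$ one can compute, with high probability, weights $w_i\ge0$, only $O^*(d)$ of them non-zero, such that $\hat\Gamma(x)=\sum_iw_i\gamma_i(a_i\cdot x)$ satisfies $|\hat\Gamma(x)-\Gamma(x)|\le\Gamma(x)/3$ whenever $1/2\le\Gamma(x)\le2$.
\end{lemma}

\begin{theorem}\label{th:main}
Let $1<p<\infty$. Given a point $x_{\rm in}$, a bound $E_0\ge F(x_{\rm in})-\min F$ and $\eps>0$, one can find, with probability at least $1-1/n$, a point $x$ with $F(x)\le\min F+\eps$ in time
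\[
O^*\big(Z+d^\omega+d^2(n/d)^\alpha\big)\ \le\ O^*\big(Z+d^\omega+\min\{nd,d^{p/2}\}\big).
\]
Here $\alpha$ is as in \eqref{eq:time}, and the hidden polylogarithms are in $n$ and $E_0/\eps$.
\end{theorem}
\begin{proof}
It suffices to give a procedure, running in time \eqref{eq:time}, with the following property. Given $x$ and $\rho>0$ with $F(x)-\min F\ge\rho$, it decreases $F$ by $c_p\rho$ with probability at least $1/4$, where $c_p>0$ depends only on $p$. Indeed, for $\rho=E_0/2,E_0/4,\dots$ we repeat the procedure $O^*(1/c_p)$ times, keeping a new point only if it decreases $F$. With high probability each such phase takes the error from at most $2\rho$ to at most $\rho$.

Rescale $A,b,c$ so that $\rho=1$. Put $s=Ax-b$ and $\ell=-\nabla F(x)$, and write
\[
F(x+x')=F(x)-\ell\cdot x'+\cB(x') .
\]
The function $\cB$ is convex and non-negative, with $\cB(0)=0$. If $x^*$ minimizes $F$, then $\ell\cdot(x^*-x)\ge1+\cB(x^*-x)$. Dividing $x^*-x$ by $\ell\cdot(x^*-x)$, we obtain a vector $x^\circ$ with
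\[
\ell\cdot x^\circ=1,\qquad\cB(x^\circ)\le1 .
\]

\medskip\noindent\emph{The case $p\ge2$.} Let $R=\diag(|s_i|^{p-2})$. By \eqref{eq:breg}, $\|Ax^\circ\|_R\le2$ and $\|Ax^\circ\|_p\le3$. Apply Lemma \ref{lem:residual} with $g=20\ell$. Alternative (b) would give $20=g\cdot x^\circ\le4\cdot3+3\cdot2$, which is false. So with probability at least $1/2$ we get a point $x'$ as in (a). By \eqref{eq:breg}, for $0\le\eta\le1/p$,
\[
F(x+\eta x')-F(x)\le-\frac{\eta}{2000p}+8p^2\eta^2+(p\eta)^p\le-\frac\eta{2000p}+9p^2\eta^2 .
\]
The choice $\eta=1/(36000p^3)$ gives $c_p=\Omega(p^{-4})$.

\medskip\noindent\emph{The case $p<2$.} Let $\gamma_i(t)=\max(|s_i|,|t|)^{p-2}t^2$, and define $\Gamma$ as in Lemma \ref{lem:glm}. We have
\begin{equation}\label{eq:smallp}
\tfrac{p-1}4\,\Gamma\le\cB\le4\Gamma .
\end{equation}
To see this, write the $i$th term of $\cB(x')$ as $p(p-1)t^2\int_0^1(1-\lambda)|s_i+\lambda t|^{p-2}d\lambda$ with $t=a_i\cdot x'$. This gives the lower bound, and also the upper bound when $|t|\le|s_i|/2$. When $|t|>|s_i|/2$, H\"older continuity of the derivative of $|\cdot|^p$ bounds the term by $2|t|^p\le4\gamma_i(t)$.

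Each $\sqrt{\gamma_i}$ is even, and is the minimum of $|s_i|^{p/2-1}|t|$ and $|t|^{p/2}$. It is thus concave and increasing on $\R_+$, and Lemma \ref{lem:glm} applies. Assume that the sparsification succeeds. Since $\Gamma$ and $\hat\Gamma$ are monotone along rays from the origin,
\begin{equation}\label{eq:levels}
\Gamma(x')\le1\Rightarrow\hat\Gamma(x')\le2,\qquad\hat\Gamma(x')\le\tfrac12\Rightarrow\Gamma(x')\le1 .
\end{equation}
Let $\hat A$ have the $O^*(d)$ rows $w_i^{1/p}a_i$ with $w_i>0$. It has full column rank by \eqref{eq:levels}. Let $R_{ii}=w_i^{2/p-1}|s_i|^{2-p}$. Then
\[
\hat\Gamma(x')=\sum_i\hat\gamma_i((\hat Ax')_i),\qquad\hat\gamma_i(t)=\min\{t^2/R_{ii},\,|t|^p\},
\]
where the first option is dropped if $R_{ii}=0$.

We now pass to the dual. Choose any $\hat x$ with $\ell\cdot\hat x=1$. Let $V=\{\hat Ax':\ell\cdot x'=0\}$, and let the columns of $N$ be a basis of $V^\perp$. Apply Lemma \ref{lem:residual} with exponent $q>2$ to the matrix $N$ (ignoring zero rows), to $R$, and to
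\[
g=\kappa N^\top\hat A\hat x,\qquad\kappa=\frac{p-1}{2500q}.
\]
All dimensions are $O^*(d)$, so this takes time $O^*(d^\omega)$, including the computation of $N$, $u$ and $u'$.

Alternative (a) is impossible. Let $x^\bullet=\frac{p-1}4x^\circ$. By convexity of $\cB$, \eqref{eq:smallp} and \eqref{eq:levels}, we have $\hat\Gamma(x^\bullet)\le2$. Splitting the coordinates according to which option attains $\hat\gamma_i$, we get $\hat Ax^\bullet\cdot\zeta\le2\|\zeta\|_R+2\|\zeta\|_q$ for every $\zeta$. Since $\hat A(\hat x-x^\circ)\in V$, a point $\chi$ as in (a) would satisfy
\[
\frac1{100q}\le g\cdot\chi=\frac{4\kappa}{p-1}\,\hat Ax^\bullet\cdot N\chi\le\frac{24\kappa}{p-1}<\frac1{100q}.
\]

So with probability at least $1/2$ we obtain $u,u'$ with $\|u\|_p\le4$, $\|u'\|_R\le3$ and $u+Ru'\in\kappa\hat A\hat x+V$. Solving a linear system gives $x'$ with $\hat Ax'=u+Ru'$ and $\ell\cdot x'=\kappa$. Since $\hat\gamma_i(s+t)\le4\hat\gamma_i(s)+4\hat\gamma_i(t)$, we have $\hat\Gamma(x')\le4(4^p+9)\le100$. Both $\Gamma$ and $\hat\Gamma$ shrink by a factor at least $\eta^p$ when their argument is multiplied by $\eta\le1$. Hence $\hat\Gamma(x'/200)\le1/2$, so $\Gamma(x'/200)\le1$, and for $\eta\le1$
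\[
F(x+\eta x'/200)-F(x)\le-\eta\kappa/200+4\eta^p .
\]
The choice $\eta=(\kappa/1600)^{1/(p-1)}$ gives $c_p=q^{-O(q)}$.
\end{proof}

\begin{remark}
If $c=0$, a $2$-approximate least squares solution has $F(x_{\rm in})\le(2\sqrt n)^p\min F$. Taking $E_0=F(x_{\rm in})$, we obtain relative error $\eps$ with a polylogarithmic dependence on $1/\eps$. Since the dependence on $p\ge2$ is polynomial, the choice $p=\eps^{-1}\log n$ also gives a $(1+O(\eps))$-approximation to $\ell_\infty$ regression in time $(nd+d^\omega)\,\mathrm{poly}(\log n,1/\eps)$.
\end{remark}

\section{Self-concordance lower bound for $\ell_p^n$ balls}\label{sec:lb}
\begin{definition}[\cite{NN94}]
A $\nu$-self-concordant barrier on a convex body $\cK$ is a $C^3$ convex function $\Phi$ on $\mathrm{int}(\cK)$ which tends to $+\infty$ at the boundary and satisfies, for all $x$ and $h$,
\[
|\nabla^3\Phi(x)[h,h,h]|\le2(\nabla^2\Phi(x)[h,h])^{3/2},\qquad(\nabla\Phi(x)[h])^2\le\nu\,\nabla^2\Phi(x)[h,h].
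\]
\end{definition}

Every convex body in $\R^n$ has such a barrier with $\nu=O(n)$ \cite{NN94}, so the next bound has the optimal order in $n$.

\begin{theorem}\label{th:barrier}
Let $p\in[1,\infty]$, $p\ne2$, and $\delta=1-2^{-|1/2-1/p|}$. Every $\nu$-self-concordant barrier on the unit ball of $\ell_p^n$ satisfies
\[
\nu\ge\frac{\delta^6}{\log(4/\delta)}\Big\lfloor\frac n2\Big\rfloor .
\]
\end{theorem}

We use one general property of barriers \cite[Prop.~2.3.2]{NN94}. For $x\in\mathrm{int}(\cK)$, $y\in\cK$ and $0<\eta\le1$,
\begin{equation}\label{eq:growth}
\Phi(\eta x+(1-\eta)y)\le\Phi(x)+\nu\log(1/\eta).
\end{equation}

The proof in \cite{BCLL18} follows a random walk and needs symmetry to control the Hessian along it. We instead pass to the Moreau envelope of $\Phi$, whose third derivative is bounded everywhere. Lindeberg's replacement method then shows that the envelope cannot distinguish two product distributions with the same mean and covariance, whereas the $\ell_p$ ball can. Self-concordance is also used for a universality argument in \cite{KS26}, for a different purpose.

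\begin{lemma}\label{lem:moreau}
For $\kappa>0$, the function $\psi(x)=\min_y\{\Phi(y)+\frac\kappa2\|x-y\|_2^2\}$ is $C^3$ on $\R^n$ and satisfies $|\nabla^3\psi(x)[h,h,h]|\le\frac14\kappa^{3/2}\|h\|_2^3$.
\end{lemma}
\begin{proof}
The minimizer $y=y(x)$ solves $\nabla\Phi(y)=\kappa(x-y)$. Let $H=\nabla^2\Phi(y)$. By the implicit function theorem $y(\cdot)$ is $C^2$, and its derivative in the direction $h$ is $u=\kappa(H+\kappa I)^{-1}h$. Since $\nabla\psi(x)=\kappa(x-y(x))$, we get $\nabla^2\psi(x)=\kappa I-\kappa^2(H+\kappa I)^{-1}$. Differentiating once more gives
\[
\nabla^3\psi(x)[h,h,h]=\nabla^3\Phi(y)[u,u,u].
\]
Finally $u^\top Hu\le\frac\kappa4\|h\|_2^2$, because $\lambda/(\lambda+\kappa)^2\le1/(4\kappa)$ for all $\lambda\ge0$. The claim follows from self-concordance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:barrier}]
Restricting to a coordinate hyperplane if necessary, we may assume that $n$ is even. Group the coordinates in pairs. Let $X$ and $Y$ be random vectors with independent pairs, which are uniform on $\{(\pm1,\pm1)\}$ for $X$ and uniform on $\{(\pm\sqrt2,0),(0,\pm\sqrt2)\}$ for $Y$. In both cases a pair has mean zero, identity covariance and Euclidean norm $\sqrt2$.

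The norms $\|X\|_p=n^{1/p}$ and $\|Y\|_p=2^{1/2-1/p}n^{1/p}$ are deterministic. Let $U$ be the vector with the smaller norm and $V$ the other one, so that $\|U\|_p=(1-\delta)\|V\|_p$. The parameter $\nu$ is invariant under scaling, so we may assume that $\cK$ is the $\ell_p$ ball of radius $\|U\|_p$. We may also assume that $\min\Phi=0$.

The origin is the midpoint of the minimizer of $\Phi$ and its opposite, so \eqref{eq:growth} gives $\Phi(0)\le\nu\log2$. A second application gives $\Phi((1-\delta/2)U)\le\nu\log(4/\delta)$. Therefore
\[
\psi(U)\le\nu\log(4/\delta)+\kappa\delta^2n/8 .
\]
The non-zero coordinates of $V$ all have the same modulus, so $\|V\|_q\|V\|_p=\|V\|_2^2=n$. For $y\in\cK$, H\"older's inequality gives $V\cdot y\le(1-\delta)n$, whence $\|V-y\|_2\ge\delta\sqrt n$. Therefore
\[
\psi(V)\ge\kappa\delta^2n/2 .
\]

Now replace the pairs of $U$ by those of $V$, one at a time. At each replacement, expand $\psi$ to second order in that pair around $0$. The terms of order at most two have the same expectation before and after the replacement. By Lemma \ref{lem:moreau}, the two remainders contribute at most $2\cdot\frac16\cdot\frac14\kappa^{3/2}\cdot2^{3/2}\le\kappa^{3/2}/4$. There are $n/2$ pairs, so $\E\psi(V)-\E\psi(U)\le\kappa^{3/2}n/8$. Combining the three estimates,
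\[
\nu\log(4/\delta)\ge\frac n8\big(3\kappa\delta^2-\kappa^{3/2}\big).
\]
For $\kappa=4\delta^4$ the right-hand side equals $\delta^6n/2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKPS19} D.~Adil, R.~Kyng, R.~Peng and S.~Sachdeva. Iterative refinement for $\ell_p$-norm regression. \emph{SODA}, 2019.
\bibitem{APS19} D.~Adil, R.~Peng and S.~Sachdeva. Fast, provably convergent IRLS algorithm for $p$-norm linear regression. \emph{NeurIPS}, 2019.
\bibitem{BLLSSSW21} J.~van den Brand, Y.~T.~Lee, Y.~P.~Liu, T.~Saranurak, A.~Sidford, Z.~Song and D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. \emph{STOC}, 2021.
\bibitem{BLSS20} J.~van den Brand, Y.~T.~Lee, A.~Sidford and Z.~Song. Solving tall dense linear programs in nearly linear time. \emph{STOC}, 2020.
\bibitem{BCLL18} S.~Bubeck, M.~B.~Cohen, Y.~T.~Lee and Y.~Li. An homotopy method for $\ell_p$ regression provably beyond self-concordance and in input-sparsity time. \emph{STOC}, 2018. arXiv:1711.01328.
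\bibitem{CJJS24} Y.~Carmon, A.~Jambulapati, Y.~Jin and A.~Sidford. A whole new ball game: a primal accelerated method for matrix games and minimizing the maximum of smooth functions. \emph{SODA}, 2024.
\bibitem{CHW12} K.~L.~Clarkson, E.~Hazan and D.~P.~Woodruff. Sublinear optimization for machine learning. \emph{J. ACM}, 2012.
\bibitem{CW13} K.~L.~Clarkson and D.~P.~Woodruff. Low rank approximation and regression in input sparsity time. \emph{STOC}, 2013.
\bibitem{CCLY19} M.~B.~Cohen, B.~Cousins, Y.~T.~Lee and X.~Yang. A near-optimal algorithm for approximating the John ellipsoid. \emph{COLT}, 2019.
\bibitem{CLMMPS15} M.~B.~Cohen, Y.~T.~Lee, C.~Musco, C.~Musco, R.~Peng and A.~Sidford. Uniform sampling for matrix approximation. \emph{ITCS}, 2015.
\bibitem{CLS19} M.~B.~Cohen, Y.~T.~Lee and Z.~Song. Solving linear programs in the current matrix multiplication time. \emph{STOC}, 2019.
\bibitem{DJ19} J.~Diakonikolas and M.~I.~Jordan. Generalized momentum-based methods: a Hamiltonian perspective. arXiv:1906.00436, 2019.
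\bibitem{FW25} Q.~Fu and A.~Wibisono. Hamiltonian descent algorithms for optimization: accelerated rates via randomized integration time. arXiv:2505.12553, 2025.
\bibitem{GPV21} M.~Ghadiri, R.~Peng and S.~S.~Vempala. Faster $p$-norm regression using sparsity. arXiv:2109.11537, 2021.
\bibitem{JLLS24} A.~Jambulapati, J.~R.~Lee, Y.~P.~Liu and A.~Sidford. Sparsifying generalized linear models. \emph{STOC}, 2024. arXiv:2311.18145.
\bibitem{JLS22} A.~Jambulapati, Y.~P.~Liu and A.~Sidford. Improved iteration complexities for overconstrained $p$-norm regression. \emph{STOC}, 2022. arXiv:2111.01848.
\bibitem{KS26} F.~Koehler and Y.~Sohn. Universality and sharp thresholds for ellipsoid fitting. arXiv:2608.27372, 2026.
\bibitem{LSZ19} Y.~T.~Lee, Z.~Song and Q.~Zhang. Solving empirical risk minimization in the current matrix multiplication time. \emph{COLT}, 2019.
\bibitem{NN94} Y.~Nesterov and A.~Nemirovski. \emph{Interior-point polynomial algorithms in convex programming}. SIAM, 1994.
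\bibitem{OAI26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, 2026.
\bibitem{Son26} Z.~Song. Solving linear programs in the matrix multiplication time. Preprint, 2026.
\bibitem{Wan24} J.-K.~Wang. Frictionless Hamiltonian descent and coordinate Hamiltonian descent for strongly convex quadratic problems. arXiv:2402.13988, 2024.
\end{thebibliography}
\end{document}
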